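\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{question}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\id}{\mathrm{id}}

\title[Symplectomorphic surfaces which are not deformation equivalent]{Simply connected surfaces which are symplectomorphic but not deformation equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the diffeomorphic $abc$ surfaces of Catanese and Wajnryb are symplectomorphic for their canonical symplectic forms. Hence a single simply connected symplectic $4$-manifold can underlie arbitrarily many deformation types of canonically polarized surfaces.
\end{abstract}

\maketitle

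\section{Introduction}
\noindent
Let $S$ be a smooth projective surface with ample canonical class. The K\"ahler forms $\omega$ satisfying
$$[\omega]=K_S\in H^2(S,\R)$$
make up a convex set, so by Moser's theorem they define one symplectic manifold. Catanese \cite{cat09} calls this the \emph{canonical symplectic structure}, and shows that it depends only on the deformation type of $S$. The converse is a symplectic form of the speculation of Friedman and Morgan \cite{fm} that diffeomorphic surfaces are deformation equivalent. It has remained open in the simply connected case; see \cite{cat09,cw,clw}.

\begin{question}\label{question}
Suppose that two simply connected surfaces of general type have symplectomorphic canonical structures. Are they deformation equivalent?
\end{question}

\noindent
Without the hypothesis on $\pi_1$ the answer is no: Manetti's surfaces \cite{manetti} are canonically symplectomorphic \cite{cat09}. Catanese and Wajnryb \cite{cw} found simply connected surfaces, the $abc$ surfaces, which are diffeomorphic but not deformation equivalent. They left open whether these are canonically symplectomorphic, and braid monodromy invariants were later developed with the aim of telling them apart \cite{clw}. Horikawa surfaces, the other classical candidates, have recently been shown to be diffeomorphic \cite{ak}, and their canonical forms are compared by means of Lagrangian spheres in \cite{aak}. We settle Question \ref{question}:

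\begin{thm}\label{main}
For every $h\geq 2$, there are $h$ simply connected surfaces with ample canonical class which are all canonically symplectomorphic, and no two of which are deformation equivalent.
\end{thm}

\noindent
A surface of type $(a,b,c)$ is the fiber product of two double covers of $\PP^1\times\PP^1$, with branch curves of bidegrees $(2a,2b)$ and $(2c,2b)$. Theorem \ref{main} follows from the next statement, which answers the question about $abc$ surfaces for every type considered in \cite{cw}.

\begin{thm}\label{abc}
Let $b\geq 2$ and $a,c,a',c'\geq 1$, with $a+c=a'+c'$. Give surfaces of types $(a,b,c)$ and $(a',b,c')$ K\"ahler forms whose classes are pulled back from the same K\"ahler class on $\PP^1\times\PP^1$. Then they are symplectomorphic. In particular, they are canonically symplectomorphic when $a+c\geq 3$.
\end{thm}

\noindent
Our argument has a parallel in work of Greer \cite{greer}. On a rigid fiber product of elliptic surfaces, he uses symplectic parallel transport to produce a Lagrangian sphere whose Dehn twist is not the monodromy of any holomorphic degeneration. We exploit a similar gap between symplectic and holomorphic monodromy. In our fiber products, most vanishing cycles come in pairs, and a loop of holomorphic fibers twists both members of a pair at once. A loop of symplectic surfaces can twist just one of them. These additional twists are enough to turn one $abc$ surface into the next.

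Two theorems of \cite{cw} are used without proof: an identity in the mapping class group (Thm.~\ref{psi}) and the distinction between deformation types (Thm.~\ref{nondef}). Cutting the surfaces along a fiber and separating the paired nodes are also ideas from that paper. There, a lemma of Auroux on Hurwitz moves leads to an isomorphism of Lefschetz fibrations. Such an isomorphism controls the symplectic form only after a large multiple of the fiber class is added \cite{gompf05}, so it does not reach $K_S$. Our contribution is to replace the Hurwitz moves by ambient symplectic isotopies, which leave the cohomology class unchanged.

\section{The Construction}\label{construction}
\noindent
Fix $b\geq 2$. For $a,c\geq 0$, a surface of type $(a,b,c)$ is
$$S=\{z^2=f(x,y),\ w^2=g(x,y)\}\subset \OO(a,b)\oplus\OO(c,b),$$
where $f$ and $g$ have bidegrees $(2a,2b)$ and $(2c,2b)$ on $\PP^1_x\times\PP^1_y$, and define smooth curves meeting transversally. The last condition says exactly that the two equations cut out $S$ transversally. Let $F$ and $H$ be the pullbacks to $S$ of the point classes of $\PP^1_x$ and $\PP^1_y$. Then
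\begin{equation}\label{canonical}
K_S=(a+c-2)F+(2b-2)H.
\end{equation}
Fix $\alpha,\beta>0$. Since $S$ is finite over $\PP^1\times\PP^1$, the class $\alpha F+\beta H$ is K\"ahler. The admissible pairs $(f,g)$ form a connected set, so by Moser's theorem the resulting symplectic manifold depends only on the type. We denote it by $S_{a,b,c}$. To prove Thm.~\ref{abc}, it suffices to show that
$$S_{a,b,c}\simeq S_{a+1,b,c-1}\qquad (a\geq 1,\ c\geq 2).$$

We will build both sides from the same two pieces. Let $P(y)$ be a real polynomial of degree $2b$ with distinct positive roots, and set
$$C=\{z^2=P(y),\ w^2=P(-y)\},\qquad \Psi(y,z,w)=(-y,w,z).$$
This is a smooth compact curve of genus $4b-3$, and $\Psi$ is an involution of $C$. Take two further lines with affine coordinates $u$ and $v$, and consider the surfaces
\begin{align*}
X_+&:\quad z^2=f_+(u,y), && w^2=g_+(u,y), && \text{of type }(a,b,c-1);\\
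X_-&:\quad z^2=P(y), && w^2=g_-(v,y), && \text{of type }(0,b,1);\\
X'_-&:\quad z^2=g_-(v,-y), && w^2=P(-y), && \text{of type }(1,b,0).
\end{align*}
We require $f_+(0,y)=P(y)$ and $g_+(0,y)=g_-(0,y)=P(-y)$, so that all three have the fiber $C$ over $0$. Subject to this, $g_-$ is general, and $f_+,g_+$ are chosen in Prop.~\ref{mono} below. The formula for $\Psi$ also defines an isomorphism $X_-\to X_-'$ over $\PP^1_v$.

Over $\PP^1_u\times\PP^1_v\times\PP^1_y$, define $Z\subset\OO(a,0,b)\oplus\OO(c-1,1,b)$ by
$$z^2=f_+(u,y),\qquad w^2=g_+(u,y)+g_-(v,y)-P(-y),$$
and define $Z'\subset\OO(a,1,b)\oplus\OO(c-1,0,b)$ by
$$z^2=f_+(u,y)+g_-(v,-y)-P(y),\qquad w^2=g_+(u,y).$$
Both restrict to $X_+$ over $v=0$. Over $u=0$ they restrict to $X_-$ and $X'_-$, respectively. Give all line bundles their Fubini--Study metrics, and let $\sigma_u,\sigma_v,\sigma_y$ be the Fubini--Study forms of area $1$. For small $\epsilon>0$, the form
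$$\Omega=\tfrac{\alpha}{3}\sigma_u+\tfrac{\alpha}{3}\sigma_v+\beta\sigma_y+\epsilon\, i\partial\bar\partial\left(|z|^2+|w|^2\right)$$
is K\"ahler near the compact sets $Z$ and $Z'$ in their ambient bundles. The two versions of $\Omega$ agree on $X_+$, and they correspond under $\Psi:X_-\to X_-'$. We write $\sigma=\Omega|_C$.

Let $\Sigma$ be the Riemann sphere with coordinate $\zeta=e^{r+i\theta}$. Choose an area form $\tau$ on $\Sigma$ of total area $\alpha/3$, equal to a constant multiple of $dr\wedge d\theta$ on the annulus $A=\{|r|\leq 1\}$. For a smooth map $j:\Sigma\to\PP^1_u\times\PP^1_v$ of bidegree $(1,1)$, we pull back $Z$ and put
$$\pi:M_j=j^*Z\to\Sigma,\qquad \omega_j=j^*\Omega+\pi^*\tau.$$
The class of $\omega_j$ is $\alpha F+\beta H$, where $F$ now comes from $\Sigma$.

Choose a smooth function $m(r)$ with $m=0$ for $r\leq 1$, $m'>0$ for $r>1$, and $m=e^r$ for large $r$. The map
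$$j_0(\zeta)=\left(m(r)e^{i\theta},\ m(-r)e^{-i\theta}\right)$$
collapses $A$ to $(0,0)$ and sends the two complementary disks onto the two punctured axes. Let $(M,\omega)=(M_{j_0},\omega_{j_0})$, and define $M'$ from $Z'$ in the same way.

\begin{prop}\label{model}
$M$ and $M'$ are closed symplectic manifolds. There are symplectomorphisms $M\simeq S_{a,b,c}$ and $M'\simeq S_{a+1,b,c-1}$ preserving the classes $F$ and $H$.
\end{prop}
\begin{proof}
Call $j$ \emph{good} if the equations of $M_j$ are transverse and $\omega_j$ is nondegenerate. At a point of $M_j$, both conditions are open conditions on the corresponding point of $Z$ and on the $1$-jet of $j$. By compactness, goodness is $C^1$-open. By Moser's theorem, a path of good maps gives symplectomorphic manifolds.

The map $j_0$ is good. Indeed, over $r>1$ and $r<-1$ it identifies $M$ with $X_\pm\smallsetminus C$, and there $\omega$ is the sum of a K\"ahler form and a semipositive $(1,1)$-form. On $A$ we have $dj_0=0$, and
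\begin{equation}\label{neck}
\left(\pi^{-1}(A),\omega\right)=(A\times C,\ \tau+\sigma).
\end{equation}

For $t>0$, define $j_t(\zeta)=(|u|e^{i\theta},|v|e^{-i\theta})$ by the equation $|u||v|=t^2$ and
$$|u|=m(r)+te^r\quad (r\geq 0),\qquad |v|=m(-r)+te^{-r}\quad (r\leq 0).$$
This is an orientation preserving diffeomorphism onto the curve $uv=t^2$. We claim that $j_t\to j_0$ in $C^1$ as $t\to0$. This is clear near the poles. On a compact interval of $r\geq 0$, the only term which needs attention is $t^2m'/(m+te^r)^2$, which appears in $\partial_r|v|$. It is at most $tm'$ where $m\geq\sqrt t$. Elsewhere it is at most $m'$, and the supremum of $m'$ on $\{m\leq\sqrt t\}$ tends to $0$. The case $r\leq0$ is symmetric.

For small $t$, it follows that $j_0$ is joined to $j_t$ by a path of good maps. Now $M_{j_t}$ is the restriction of $Z$ to $uv=t^2$. This is a surface of type $(a,b,c)$, on which $\omega_{j_t}$ is a K\"ahler form. For $Z'$ the argument is the same, and the type is $(a+1,b,c-1)$.
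\end{proof}

\noindent
Cut $M$ along $r=0$ into the halves $V_+=\{r\geq 0\}$ and $V_-=\{r\leq 0\}$, each with boundary $S^1\times C$. Given a symplectomorphism $\psi$ of $(C,\sigma)$, let $M_\psi$ be obtained by gluing $\partial V_-$ to $\partial V_+$ via $\id\times\psi$. By (\ref{neck}), this is a symplectic manifold fibered over $\Sigma$. It is a symplectic sum in the sense of Gompf \cite{gompf95}. The positive half of $M'$ is $V_+$, and $\Psi$ identifies $V_-$ with its negative half. Therefore
\begin{equation}\label{reglue}
M=M_{\id},\qquad M'\simeq M_\Psi,
\end{equation}
compatibly with the maps to $\Sigma$.

\section{Bidouble Covers of the Line}
\noindent
The map $C\to\PP^1_y$ has Galois group $(\mathbb Z/2\mathbb Z)^2$. It is branched over the set $B_1$ of roots of $P(y)$ and the set $B_2=-B_1$. Let $G$ be the group of mapping classes of $\PP^1_y$ which preserve $B_1$ and $B_2$ separately.

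By an \emph{arc} we mean an embedded interval in $\PP^1_y$ which meets $B_1\cup B_2$ exactly in its endpoints. There are three kinds of arcs, according to the sets containing the endpoints, and $G$ is transitive on the isotopy classes of each kind. The preimage in $C$ of an arc with both ends in the same $B_i$ is a pair of disjoint circles. The preimage of an arc from $B_1$ to $B_2$ is a single circle. We call all these circles \emph{standard}. The main topological step of \cite{cw} is the following.

\begin{thm}[Catanese--Wajnryb \cite{cw}]\label{psi}
For $b\geq 2$, the mapping class of $\Psi$ lies in the group generated by the Dehn twists about standard circles.
\end{thm}

\noindent
To use this, we need $X_+\to\PP^1_u$ to have enough monodromy. Moving around a loop of smooth fibers braids the branch points. This gives an element of $G$, and the monodromy on $C$ is a lift of that element.

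\begin{prop}\label{mono}
We can choose $f_+$ and $g_+$ so that:
\begin{enumerate}
\item every element of $G$ has a lift in the monodromy group of $X_+\to\PP^1_u$;
\item for each of the three kinds of arcs, there is a fiber with only nondegenerate critical points whose vanishing cycles, along a suitable path, are all of the circles over one arc of that kind.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\C^{4b}$ be the space of pairs $(p,q)$ of monic polynomials of degree $2b$ in $y$, and let $\Delta$ be the hypersurface where $pq$ has a repeated root. The fundamental group of $\C^{4b}\smallsetminus\Delta$ is the braid group on two colors, which surjects onto $G$. Consider the parallel lines
$$x\mapsto (p-x,\ q-2x).$$
The discriminants of $p-x$ and $q-2x$, and their resultant, are polynomials in $x$ whose leading coefficients are nonzero and independent of $(p,q)$. So $\Delta$ is finite over the space of these lines. By the Zariski--van Kampen theorem, a general such line $\ell$ is transverse to $\Delta$, meets all three components, and induces a surjection
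$$\pi_1(\ell\smallsetminus\Delta)\to\pi_1(\C^{4b}\smallsetminus\Delta).$$
Fix $\ell$, and a closed disk $D\subset\ell$ with $\ell\cap\Delta$ in its interior. Put $x=1/u$ and
$$f_+=\tilde f+Ru^{2a-1}\left(u\,p(y)-1\right),\qquad g_+=\tilde g+Ru^{2c-3}\left(u\,q(y)-2\right).$$
Here $\tilde f$ and $\tilde g$ have bidegrees $(2a,2b)$ and $(2c-2,2b)$, and restrict to $P(y)$ and $P(-y)$ at $u=0$. The added terms vanish at $u=0$, because $a\geq1$ and $c\geq2$.

Let $(\tilde f,\tilde g)$ range over a bounded open set of such pairs, and take $R$ large. Over $D$, the branch points are then a small perturbation of the family given by $\ell$. Thus the collisions remain simple and the braid monodromy is still onto $G$, which gives (1). By Bertini's theorem, $X_+$ is smooth for general $(\tilde f,\tilde g)$.

For (2), a simple collision within $B_1$ has the local form $z^2=y^2-\xi$ with $w\neq 0$, where $\xi$ is a coordinate on the base. There is one node for each sign of $w$, and the vanishing cycles are the two circles over the short arc. The same holds for $B_2$. A simple collision between $B_1$ and $B_2$ has the form $z^2=y-\xi$, $w^2=y+\xi$. This gives the single node $w^2-z^2=2\xi$, whose vanishing cycle is the circle over the short arc.
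\end{proof}

\section{Isotopies of the fiber}
\noindent
We say that a symplectomorphism $\psi$ of $C$ \emph{extends} if there is a symplectomorphism $\Theta$ of $V_+$ which equals $\id\times\psi$ near the boundary. In that case, $\Theta$ on $V_+$ and the identity on $V_-$ fit together to give
\begin{equation}\label{extends}
M\simeq M_\psi,
\end{equation}
a symplectomorphism preserving the fiber class. The maps which extend form a group. Let $\Gamma$ be its image in the mapping class group of $C$.

Collapse each circle $S^1\times\{\mathrm{pt}\}$ in $\partial V_+$ to a point. By (\ref{neck}), the result is a closed symplectic manifold $M_+$ fibered over a sphere. The collapsed boundary is a copy of $C$, with a symplectic product neighborhood $D^2\times C$. To show that $\psi$ extends, it suffices to find a symplectomorphism of $M_+$ equal to $\id\times\psi$ near $C$.

\begin{prop}\label{loop}
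Let $C_s\subset M_+$, $s\in[0,1]$, be a smooth family of closed symplectic surfaces with $C_0=C_1=C$. Suppose that their normal bundles carry a continuous family of framings, homotopic to the product framing at $s=0$ and $s=1$. Then the monodromy of the family lies in $\Gamma$.
\end{prop}
\begin{proof}
Any smooth family of closed symplectic submanifolds is induced by an ambient symplectic isotopy \cite[Prop.~4]{auroux}. So there are symplectomorphisms $\Theta_s$ of $M_+$ with $\Theta_0=\id$ and $\Theta_s(C)=C_s$. The restriction $\psi=\Theta_1|_C$ represents the monodromy.

The symplectic germ $\Phi=\Theta_1\circ(\id\times\psi)^{-1}$ along $C$ fixes $C$ pointwise. It acts on the symplectic normal bundle by a map $C\to SL_2(\R)$, which is null-homotopic because of the framings. A null-homotopy is generated by Hamiltonians which are quadratic on the normal planes. After composing with their flow, we obtain a germ with identity derivative along $C$, and Moser's argument joins this to the identity through symplectic germs fixing $C$.

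Thus $\Phi$ is the end of an isotopy of symplectic germs fixing $C$ pointwise. The generating closed $1$-forms vanish along $C$, so they are exact near $C$. Cutting off their primitives gives a symplectomorphism $\tilde\Phi$ of $M_+$ equal to $\Phi$ near $C$. Then $\tilde\Phi^{-1}\circ\Theta_1=\id\times\psi$ near $C$.
\end{proof}

\noindent
Loops of smooth fibers satisfy these hypotheses, with framings pulled back from the base. Hence $\Gamma$ contains the monodromy group of $X_+\to\PP^1_u$. For a fiber with two nodes, this gives only the product of the two Dehn twists. The only holomorphic curves in the fiber class are the fibers themselves, so to separate the twists we move outside the holomorphic category.

\begin{prop}\label{single}
Suppose that all the critical points on some fiber of $X_+\to\PP^1_u$ are nondegenerate. Then $\Gamma$ contains the Dehn twist about each individual vanishing cycle of that fiber.
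\end{prop}
\begin{proof}
Near this fiber, $M_+$ is an open subset of $X_+$ with a K\"ahler form. Let $\xi$ be the pullback of a holomorphic coordinate on the base, centered at the critical value. Let $n_1,\dots,n_k$ be the nodes, and choose a smooth function $\chi$ equal to $1$ near $n_1$ and to $0$ near the other nodes. For small nonzero $\delta_1,\delta_2\in\C$, consider
$$C(\delta_1,\delta_2)=\{\xi-(\delta_1-\delta_2)\chi=\delta_2\}.$$
Near $n_1$ this is the smooth holomorphic curve $\xi=\delta_1$, and near the other nodes it is $\xi=\delta_2$. Away from fixed neighborhoods of the nodes, $\xi$ is a submersion with symplectic fibers, and the defining function is $C^1$-close to $\xi$. So $C(\delta_1,\delta_2)$ is a smooth symplectic surface. Its defining function frames the normal bundle. When $\delta_1=\delta_2$, we recover an actual fiber with its usual framing.

Away from the nodes, this family extends smoothly over the whole bidisk of parameters, so it is trivial there. Near $n_1$ it is the Milnor fibration with parameter $\delta_1$, and near the other nodes it depends only on $\delta_2$. By the Picard--Lefschetz formula, the monodromy of the loop
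$$s\mapsto C(e^{2\pi i s}\delta,\delta)$$
is the Dehn twist about the vanishing cycle of $n_1$ alone. Join this loop to $C$ through smooth fibers along the vanishing path, and apply Prop.~\ref{loop}.
\end{proof}

\begin{prop}\label{gamma}
$\Psi$ is isotopic to a symplectomorphism of $C$ which extends.
\end{prop}
\begin{proof}
By Prop.~\ref{mono}(2) and Prop.~\ref{single}, the group $\Gamma$ contains the twist about each circle over one arc of each kind. Any other arc is isotopic to the image of one of these under an element of $G$. That element has a lift in $\Gamma$ by Prop.~\ref{mono}(1). Conjugating by the lift, we find that $\Gamma$ contains the twist about every standard circle. Now apply Thm.~\ref{psi}.
\end{proof}

\section{Cohomology class of $\omega$}
\noindent
Isotopic gluing maps need not give cohomologous forms, since the isotopy may have flux. We rule this out by comparing the symplectic class with the canonical class $K=-c_1$. By (\ref{canonical}) and Prop.~\ref{model}, both $M$ and $M'$ satisfy
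\begin{equation}\label{class}
[\omega]=\lambda K+\mu F,\qquad \lambda=\frac{\beta}{2b-2},\quad \mu=\alpha-\lambda(a+c-2).
\end{equation}
The next argument is close to the discussion of Luttinger surgery in \cite{adk}, and to the use of monotone symplectomorphisms in \cite{seidel}.

\begin{prop}\label{flux}
Let $\psi_0$ and $\psi_1$ be isotopic symplectomorphisms of $C$. If $M_{\psi_0}$ and $M_{\psi_1}$ both satisfy \textup{(\ref{class})}, then they are symplectomorphic.
\end{prop}
\begin{proof}
Isotopic area preserving maps of a closed surface are isotopic through area preserving maps, by Moser's theorem. Choose such an isotopy $\phi_r$, $r\in[0,1]$, equal to $\psi_1\psi_0^{-1}$ near $r=0$ and to the identity near $r=1$. Define a diffeomorphism
$$T:M_{\psi_0}\to M_{\psi_1}$$
by $(r,\theta,\nu)\mapsto(r,\theta,\phi_r(\nu))$ on the collar $[0,1]\times S^1\times C\subset V_+$, and by the identity on $V_-$ and on the rest of $V_+$. It commutes with the maps to $\Sigma$, so it preserves $F$. If $\omega_0$ and $\omega_1$ denote the two symplectic forms, then
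$$T^*\omega_1=\omega_0+\eta,\qquad \eta=dr\wedge\gamma_r,$$
where the $\gamma_r$ are $1$-forms on $C$ which vanish for $r$ near $0$ and $1$. The form $\eta$ is closed, and $\eta\wedge\eta=0$. We also have $\eta\wedge\tau=0$ because $\tau$ is a multiple of $dr\wedge d\theta$, and $\eta\wedge\sigma=0$ because $C$ has real dimension $2$. Hence
$$(\omega_0+s\eta)^2=\omega_0^2\qquad\text{for all } s\in[0,1].$$
So $\omega_0+s\eta$ is a path of symplectic forms, which implies that $T$ preserves $K$. Now (\ref{class}) gives $[\eta]=0$, and Moser's theorem applies to this path.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abc}]
By Prop.~\ref{gamma}, there is a symplectomorphism $\psi$ isotopic to $\Psi$ which extends. By (\ref{extends}), $M_\psi$ is symplectomorphic to $M$ and satisfies (\ref{class}). By (\ref{reglue}), $M_\Psi$ satisfies (\ref{class}) as well. Combining Prop.~\ref{model} and Prop.~\ref{flux}, we obtain
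$$S_{a,b,c}\simeq M\simeq M_\psi\simeq M_\Psi\simeq M'\simeq S_{a+1,b,c-1}$$
for $a\geq 1$ and $c\geq 2$. Iterating connects any two types in the statement. When $a+c\geq 3$, the choice $\alpha=a+c-2$, $\beta=2b-2$ gives the canonical structures.
\end{proof}

\section{Deformations of $S$}
\noindent
A surface of type $(a,b,c)$ with $a,b,c\geq 1$ is simply connected \cite{cat84}. If moreover $a+c\geq 3$ and $b\geq 2$, then (\ref{canonical}) shows that $K_S$ is ample, with
$$K_S^2=16(a+c-2)(b-1).$$
In a suitable range, the different types lie in different connected components of the moduli space.

\begin{thm}[Catanese--Wajnryb \cite{cw}]\label{nondef}
Let $a,b,c,k$ be positive even integers such that
$$c-k\geq 4,\qquad a\geq 2c+1,\qquad b\geq c+2,\qquad a\geq b+2.$$
Then surfaces of types $(a,b,c)$ and $(a+k,b,c-k)$ are not deformation equivalent.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
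For $1\leq i\leq h$, let $S_i$ be a surface of type $(a_i,b,c_i)$, where
$$b=2h+4,\qquad c_i=2i+2,\qquad a_i=6h+8-c_i.$$
These surfaces are simply connected and have ample canonical class. Since $a_i+c_i$ does not depend on $i$, they are canonically symplectomorphic by Thm.~\ref{abc}. All the parameters are even, with $4\leq c_i\leq 2h+2$ and $a_i\geq 4h+6$. For $j<i$, we may therefore apply Thm.~\ref{nondef} to $(a_i,b,c_i)$ with $k=c_i-c_j$. It shows that $S_i$ and $S_j$ are not deformation equivalent.
\end{proof}

\begin{remark}
For $h=2$ we get the types $(14,8,6)$ and $(16,8,4)$, with $K^2=2016$ and $\chi(\OO)=412$. Each type contains surfaces defined over $\R$, so the failure of deformation equivalence is not explained by complex conjugation.
\end{remark}

\end{document}
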